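# The Exact Maximum Satisfiability of Random Formulas with Long Clauses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Achlioptas, Naor and Peres located the threshold for $p$-satisfiability of a random $k$-CNF up to a relative error $\delta_k=O(k2^{-k/2})$. We determine it exactly for every $p\in(0,1)$ and all sufficiently large $k$. It equals the one-step replica symmetry breaking (1RSB) prediction, which is computed from the fixed point of an explicit contraction. The formula holds at all densities from $(1+2^{-k/9})2^k\ln2$ to $4^k/k^{22}$. We deduce a closed-form expression for the threshold whose additive error tends to zero for fixed $p$. We also show that the best possible $\delta_k$, uniformly over $p\in(0,1]$, is asymptotic to $2^{-k/2}/\sqrt{2\pi k(\ln 2)^3}$.

## 1 Introduction

Let $F_k(n,m)$ consist of $m$ independent clauses, each made of $k$ independent uniform literals on $n$ variables. Write $U(\sigma)$ for the number of clauses violated by an assignment $\sigma$. For $p\in(0,1]$ put $q=1-p$, and call the formula *$p$-satisfiable* if $\min U\le q2^{-k}m$.

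Let $r_k(p)$ be the supremum of the $r$ for which $F_k(n,rn)$ is $p$-satisfiable with high probability (w.h.p.). Let $r_k^*(p)$ be the infimum of the $r$ for which w.h.p. it is not. Set
$$I=1-q+q\ln q,\qquad T_k(p)=\frac{2^k\ln2}{I},\qquad \varphi=\frac{(1-\sqrt q)^2}{I}.$$
Achlioptas, Naor and Peres [1] proved that for some $\delta_k=O(k2^{-k/2})$ and all $p$,
$$(1-\delta_k)T_k(p)<r_k(p)\le r_k^*(p)\le T_k(p).\tag{1}$$
At a given $p$, their Proposition 7 yields the relative error $O(k2^{-k\varphi})$. Bayati, Gamarnik and Tetali [2] later showed that $\mathsf e(r)=\lim_n n^{-1}\mathbf E\min U$ exists.

We close the gap in (1) by evaluating $\mathsf e(r)$. Fix $r,y>0$ and a law $\pi$ on $[0,1]$, and write $\eta=e^{-y}$ and $b=1-\eta$. Take independent families $B_+,B_-$, each of $\mathrm{Po}(kr/2)$ clauses. Give each clause $c$ its own $k-1$ independent *inputs* with law $\pi$, and let $u_c$ be their product. Given these data, let $\Delta_\pm$ be the sum over $c\in B_\pm$ of independent Bernoulli$(u_c)$ variables. With $\mathbb E$ averaging over the Bernoulli variables only, put
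$$X=\mathbb E\,\eta^{\min(\Delta_+,\Delta_-)},\qquad S=\mathbb E[\eta^{\Delta_+};\Delta_+<\Delta_-]/X .$$
Let $\mathcal S\pi$ be the law of $S$. For independent $f_i\sim\pi$, define
$$\Phi_r(y,\pi)=\mathbf E\ln X-(k-1)r\,\mathbf E\ln(1-bf_1\cdots f_k).$$
Finally, let $y_0=\ln(1/q)$ and
$$R=[(1-\delta_k)T_k(p),\,T_k(p)],\qquad W=[y_0-p/k^2,\;y_0+p/k^2].$$

**Theorem 1.** *There is a constant $k_0$ such that the following holds for $k\ge k_0$ and $k^{11}2^{-k/2}\le p\le1-2^{-k/8}$. For $r\in R$ and $y\in W$, the laws $\mathcal S^L\delta_{1/2}$ converge as $L\to\infty$ to a law $\pi_{r,y}$, and*
$$\mathsf e(r)=-\inf_{y\in W}\frac{\Phi_r(y,\pi_{r,y})}{y}.\tag{2}$$
*The threshold $r_k(p)=r_k^*(p)$ is the unique $r\in R$ at which (2) equals $q2^{-k}r$.*

For independent $N_1\sim\mathrm{Po}(\lambda)$ and $N_2\sim\mathrm{Po}(\eta\lambda)$, let
$$\epsilon(\lambda,\eta)=\mathbf P(N_1<N_2)+\tfrac12\mathbf P(N_1=N_2),\qquad \epsilon_k(p)=\epsilon\big((k\ln2)/I,\,q\big).$$

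**Theorem 2.** *As $k\to\infty$:*

*(a) For fixed $q_0>0$, uniformly in $k^{11}2^{-k/2}\le p\le1-q_0$,*
$$r_k(p)=T_k(p)\Big(1-\frac{\epsilon_k(p)}{\ln2}-\frac{p^2}{2^{k+1}I}+O\big(k^22^{-k/2-k\varphi}\big)\Big).$$

*(b) Uniformly in $0<p\le\frac12$, we have $1-r_k(p)/T_k(p)=(1+O(1/k))\,\epsilon_k(p)/\ln2$.*

*(c) The optimal error in (1) is*
$$\sup_{0<p\le1}\Big(1-\frac{r_k(p)}{T_k(p)}\Big)\sim\frac{2^{-k/2}}{\sqrt{2\pi k(\ln2)^3}} .$$

Since $\varphi>1/2$, part (a) gives $r_k(p)$ for fixed $p<1$ with an exponentially small additive error. The additive error in (1) is $O(k2^{k/2})$.

### 1.1 Background

Formula (2) is the prediction of Mézard, Parisi and Zecchina [3]. For $p=1$, Coja-Oghlan and Panagiotou [4] found the threshold up to a vanishing error, namely $2^k\ln2-(1+\ln2)/2$. This is also the value of the main terms of Theorem 2(a) at $p=1$. Ding, Sly and Sun [5] proved the 1RSB prediction for $p=1$ and large $k$.

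For $p<1$, Panchenko [6] identified the limit $p\to0$ through the Parisi formula. He recently proved the Mézard–Parisi formula [7] (see also [8]). It expresses $-\mathsf e(r)$, for all $k$ and $r$, as an infimum over hierarchical trial laws of arbitrary depth. Theorem 1 solves that variational problem in the stated range: one level suffices, and the trial law is explicit. Our proof does not use [4–8].

The closest work is by Bartha, Sun and Zhang [9] on random regular NAE-SAT. They prove the one-sided 1RSB bound and show that it fails to be tight past a density of order $4^k/k^3$. They leave open whether it is tight below that density. Theorem 1 answers the corresponding question for $k$-SAT when $(1+2^{-k/9})2^k\ln2\le r\le4^k/k^{22}$.

In view of [9], the upper end of this range should be optimal up to the power of $k$. We do not obtain the optimal power, and we do not prove (2) in the narrow window $1-2^{-k/8}<p<1$.

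We borrow several tools: interpolation [10], weighting of whole clusters [3, 11], comparison with a planted model [12], the Aizenman–Sims–Starr scheme [13], and pinning [14]. The picture of weakly constrained variables forming small components is described in [9].

## 2 Outline

**Notation.** From now on $F=F_n$ has $\mathrm{Po}(rn)$ clauses, which does not change $\mathsf e(r)$. We assume that $k$ is large, $q\ge2^{-k/8}$, $r\in R$ and $y\in W$. The *main range* is $p\ge k^{11}2^{-k/2}$, and the *small range* is its complement. Put
$$t=r2^{-k},\quad\lambda=kt,\quad A(y)=\ln2-tb,\quad d=k^42^{-k/2},\quad\zeta=2^{-k\varphi}.$$
Thus $\mathbf E\sum_\sigma\eta^{U(\sigma)}=e^{nA(y)}$. We write $H$ for the binary entropy in nats. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute, while $o(1)$ and "exponentially small" refer to $n\to\infty$. Appendix A gives
$$t\asymp p^{-2},\quad b\asymp p,\quad\eta\asymp q,\quad 2^{-k}\le\zeta\le2^{-k/2},\quad\lambda(1-\sqrt\eta)^2=k\varphi\ln2+O(1).\tag{3}$$

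### 2.1 Counting clusters

Good assignments come in clusters, and the first moment counts each cluster many times. We count a cluster once, with weight $\eta$ raised to its minimum energy. As long as no single cluster carries much of the total weight, we can compute that weight by adding one variable at a time. We then increase $y$ until the best cluster takes over. At that point the total weight reveals $\mathsf e(r)$.

The threshold can be read off from $\mathsf e$, which is continuous, because $\mathsf e(r)/r$ is strictly increasing where it is positive. To see this, take an optimal assignment and keep each clause with probability $\theta<1$. A positive fraction of the surviving violated clauses contain a variable that occurs in no other surviving clause, and these can all be repaired. Hence $\mathsf e(\theta r)<\theta\mathsf e(r)$. By concentration of $\min U$ and (1), $r_k(p)=r_k^*(p)$ is the unique root of $\mathsf e(r)=qt$ in $R$.

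### 2.2 The upper bound on the threshold

The next bound is known [10]. We include a short proof.

**Lemma 1.** *For every law $\pi$, we have $\Phi_r(y,\pi)+y\mathsf e(r)\ge0$.*

*Proof.* Let $(z_\alpha)$ be a Poisson process of intensity $e^{-yz}dz$. An *external literal* draws $f\sim\pi$ and is then false with probability $f$, independently for each $\alpha$. For $s\in[0,1]$ take:

- $\mathrm{Po}(srn)$ ordinary clauses;
- $\mathrm{Po}((1-s)krn)$ clauses with one ordinary and $k-1$ fresh external literals;
- $\mathrm{Po}(s(k-1)rn)$ clauses with $k$ fresh external literals.

Let $U_s$ count violated clauses, and let $G(s)=\mathbf E\max_{\sigma,\alpha}(z_\alpha-U_s(\sigma,\alpha))$.

A new clause lowers the maximum by the measure of those $x\in[0,1]$ for which it is violated by all pairs $(\sigma,\alpha)$ within $x$ of the maximum. Let $a$ and $v$ be the probabilities that a new ordinary, respectively external, literal is false in all these pairs. By convexity,
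$$a^k-kav^{k-1}+(k-1)v^k\ge0.\tag{4}$$
Now $G'(s)$ is $-rn$ times the expected integral over $x$ of the left side, so $G(1)\le G(0)$.

Adding bounded i.i.d. variables $Y_\alpha$ to the $z_\alpha$ raises the expected maximum by $y^{-1}\ln\mathbb Ee^{yY}$. Evaluating $G(1)$ and $G(0)$ in this way gives $-\mathbf E\min U\le n\Phi_r(y,\pi)/y$. ∎

### 2.3 Choosing the weights

Let $\mathcal B(\sigma)$ be the Hamming ball of radius $n/50$ about $\sigma$, and let $Z_\sigma=\sum_{\tau\in\mathcal B(\sigma)}e^{-\beta U(\tau)}$. We choose $\beta$, a local energy $E_\sigma$ and a tolerance $\xi$ as follows.

- In the main range, $\beta=y_0+1$, $E_\sigma=\min_{\mathcal B(\sigma)}U$ and $\xi=0$.
- In the small range, $\beta=k^7y_0$, $E_\sigma=-\beta^{-1}\ln Z_\sigma$ and $\xi=k^{-2}2^{-k/2}$.

Define
$$w(\sigma)=\eta^{E_\sigma}\frac{e^{-\beta U(\sigma)}}{Z_\sigma},\quad\mathcal Z=\sum_\sigma w(\sigma),\quad\mu_F=\frac w{\mathcal Z},\quad\psi(y)=\liminf_n\frac{\mathbf E\ln\mathcal Z}n.$$
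Since $\beta\ge y$ and $Z_\sigma\ge e^{-\beta E_\sigma}\ge e^{-\beta U(\sigma)}$, we have $w(\sigma)\le\eta^{U(\sigma)}$. Moreover, adding a clause multiplies $w(\sigma)$ by a factor in
$$[\eta,e^\beta]\ \text{ if $\sigma$ satisfies it},\qquad[\eta e^{-\beta},1]\ \text{ otherwise}.\tag{5}$$
By bounded differences, any fixed deviation of $n^{-1}\ln\mathcal Z$ from its mean has exponentially small probability. Also, $\psi$ is Lipschitz in $y$.

Call $y$ *regular* if
$$\psi(y)>A(y)-d\qquad\text{and}\qquad\psi(y)+y\mathsf e(r)>\xi .$$
Call $\sigma$ *isolated* if
$$\sum_{\tau:\ dn<|\tau-\sigma|\le n/20}\eta^{(U(\tau)-U(\sigma))/2}\le e^{-dn}.\tag{6}$$
Two isolated points cannot be at a distance in $(dn,n/20]$, since each would have higher energy than the other. Choose a maximal family of isolated points at mutual distances above $dn$. The *clusters* are the balls of radius $dn$ about these points. They are disjoint and contain all isolated points.

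**Lemma 2.** *Let $y$ be regular. Outside an event of exponentially small probability, the following holds for every $G$ obtained from $F$ by adding at most one variable and at most $n^{2/3}$ clauses of any length. Here clusters and isolation refer to $F$ and its variables.*

*(i) For $\sigma$ in a cluster $C$, replacing $\mathcal B(\sigma)$ by $C$ preserves the minimizers of $U_G$ and changes $Z_\sigma$ by a factor $1+o(1)$. In particular, $C$ has weight $(1+o(1))\eta^{E_G(C)}$, where $E_G(C)$ is the local energy computed over $C$.*

*(ii) With $\mu_G$-probability $1-o(1)$, two independent samples are isolated and their distance is within $n/k$ of $n/2$.*

**Lemma 3.** *Suppose that $\Psi\ge A-d/2$ on $W$ and that $\psi(y)\ge\Psi(y)$ for every regular $y$. Then $\inf_{y\in W}(\Psi(y)+y\mathsf e(r))\le\xi$.*

A literal is *frozen false* at $\sigma$ if it is false in every minimizer of $U$ over $\mathcal B(\sigma)$. A variable is *free* if neither of its literals is frozen false. The *cost* of a partial assignment is the increase in $\min_{\mathcal B(\sigma)}U$ caused by imposing it. The next lemma is the main combinatorial step.

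**Lemma 4.** *In the main range, let $y$ be regular and fix $J$. Sample $\sigma\sim\mu_F$ and, independently, $J$ uniform variables. W.h.p. at most $pn/k^4$ variables are free, and the cost of every assignment to the $J$ variables is the sum of the costs of its coordinates.*

Write $m_j$ for the $j$th moment of a law on $[0,1]$. Call the law *admissible* if $0\le1-2m_1\le p/k^3$ and $m_2\le\frac14+\frac1k$.

**Lemma 5.** *In the main range:*

*(i) If $\pi$ is admissible, then $0\le1-2\mathbf ES=O(p\zeta)$ and $\mathbf E(S-\frac12)^2=O(k2^{-k}q^{-2})$. Also $\Phi_r(y,\pi)\ge A(y)-d/2$.*

*(ii) Let $(f,g,f')$ be a random triple with admissible marginals. Use independent copies of it as inputs, with subscripts indicating the coordinate used. Then*
$$\mathbf E\Big[\frac{X_f}{X_{f'}}(S_f-S_g)^2\Big]\le\frac12\mathbf E(f-g)^2 .$$

Taking $f'=f$ shows that $\mathcal S$ is a contraction of the admissible laws in the quadratic Wasserstein distance. So $\pi_{r,y}$ exists and is the unique admissible fixed point.

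**Proposition 6.** *In the main range, $\psi(y)\ge\Phi_r(y,\pi_{r,y})$ for regular $y$.*

**Proposition 7.** *In the small range, $\psi(y)\ge A(y)-\epsilon(\lambda,\eta)-O(k^{-3/2}2^{-k/2})$ for regular $y$.*

*Proof of Theorem 1.* By Lemma 5(i) and Proposition 6, Lemma 3 applies to $\Psi(y)=\Phi_r(y,\pi_{r,y})$. Together with Lemma 1 it gives $\inf_W(\Psi+y\mathsf e(r))=0$, which is (2). Section 2.1 then identifies the threshold. ∎

Sections 3–7 contain the probabilistic arguments. The calculations for Lemma 5 and Theorem 2 are in the appendix.

## 3 Planting and proof of Lemma 2

Let $\mathbf P_\sigma$ be the law of $F$ after multiplying by $\eta$ the intensity of the clauses violated by $\sigma$. For any property $\mathcal A$ of $(F,\sigma)$ that is invariant under sign changes,
$$\mathbf E\sum_\sigma\eta^{U(\sigma)}\mathbf 1_{\mathcal A}=e^{nA(y)}\mathbf P_\sigma(\mathcal A).\tag{7}$$
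For regular $y$, we have $\mathcal Z\ge e^{n(A-d)}$ outside an exponentially unlikely event. Hence, if $\mathbf P_\sigma(\mathcal A)\le ne^{-2dn}$, the sum in (7) is exponentially smaller than $\mathcal Z$, with the same proviso.

Under $\mathbf P_\sigma$, the terms of (6) at distance $xn$ have total mean at most
$$\exp\Big(n\big[H(x)-t(1-\sqrt\eta)^2\big(1-(1-x)^k\big)\big]\Big).$$
By (3), $t(1-\sqrt\eta)^2\ge\frac12\ln2-O(1/k)$. The square bracket is therefore at most:

- $x(\ln(1/x)-\frac k2\ln2+O(1))\le-3x$ for $k^22^{-k/2}\le x\le k^{-2}$;
- $-\Omega(kx)$ for $k^{-2}\le x\le k^{-1}$;
- $-0.01$ for $k^{-1}\le x\le\frac1{20}$, because $H(\frac1{20})<0.2$ and $(1-e^{-1})\frac{\ln2}2>0.219$.

So $\sigma$ fails to be isolated with $\mathbf P_\sigma$-probability at most $ne^{-2dn}$.

For (i), the set $\mathcal B(\sigma)\setminus C$ lies in the annulus (6) about the center of $C$. Its points have energy larger than that of the center by an amount linear in $n$. Their contribution to $Z_\sigma$ is exponentially small, as $\beta\ge y/2$. Adding $n^{2/3}$ clauses affects neither fact.

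It follows that passing to $G$ changes cluster weights by factors $e^{o(n)}$. Since $w_G\le\eta^{U_F}$, the non-isolated points remain exponentially negligible.

For pairs at distance $xn$, the expected sum of $\eta^{U(\sigma)+U(\tau)}$ is at most
$$\exp\big(n[2A+H(x)-\ln2+tb^2(1-x)^k]\big).$$
If $x\ge\frac1{20}$ and $|x-\frac12|\ge\frac1k$, this is at most $e^{n(2A-k^{-2})}$, which is negligible against $\mathcal Z^2$. Closer isolated pairs lie in a single cluster. Each cluster has weight at most $2e^{\xi n}\eta^{\min U}$; in the small range this uses $(y/\beta)H(d)\le\xi$. By regularity, that is an exponentially small fraction of $\mathcal Z$. This proves (ii). ∎

## 4 Proof of Lemma 3

We show that the left endpoint of $W$ is regular and the right endpoint is not. With $s=y-y_0$,
$$A(y)+qty=\ln2-tI+tq(e^{-s}-1+s),\qquad0\le\ln2-tI\le\delta_k.\tag{8}$$
At both endpoints this gives
$$A(y)-\frac y{y_0}A(y_0)\ge\Omega(qk^{-4})-O(\delta_k)>2d.\tag{9}$$
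At the right endpoint, $\mathcal Z\le\sum\eta^U\le(\sum q^U)^{y/y_0}$. So $\psi\le(y/y_0)A(y_0)<A-2d$ there.

Now let $y$ be the left endpoint, and put $r'=(1-\delta_k)T_k(b)$ and $t'=r'2^{-k}$. Since $T_k(b)\ge(1+\Omega(qk^{-2}))T_k(p)$, we have $r'\ge r$. By (1), $\mathsf e(r')\le\eta t'$. Each added clause lowers $\mathbf E\ln\sum\eta^U$ by at least $b2^{-k}$. Hence, at density $r$,
$$\frac1n\mathbf E\ln\sum_\sigma\eta^{U(\sigma)}\ge t'\eta\ln\eta+(t'-t)b-o(1)\ge A(y)-\delta_k-o(1).$$

Repeat the isolation argument of Section 3 with $d_0=k^22^{-k/2}$ in place of $d$, and $\sum\eta^U$ in place of $\mathcal Z$. It shows that clusters of radius $d_0n$ carry almost all of $\sum\eta^U$. Each has at most $e^{nH(d_0)}$ points and has $w$-weight at least $(1-o(1))\max_C\eta^U$. Therefore
$$\psi(y)\ge A(y)-d_0-H(d_0)>A(y)-d.$$
The first moment gives $-\mathsf e(r)\le A(y_0)/y_0$. With (9), this yields $\psi(y)+y\mathsf e(r)>d>\xi$, so $y$ is regular.

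Suppose that $\xi'=\inf_W(\Psi+y\mathsf e(r))>\xi$. The set of regular points is open in $W$. By hypothesis it equals the closed set $\{\psi\ge A-d/2,\ \psi+y\mathsf e(r)\ge\xi'\}$. This contradicts the connectedness of $W$. ∎

## 5 Proof of Lemma 4

In this section $\sigma\sim\mu_F$. Put $M=k/100$ and
$$x_0=2^{-0.45k}\ \text{ if }p\ge k^{-2},\qquad x_0=k^2pd\ \text{ if }p<k^{-2}.$$
In both cases $2^{-k}\le x_0\le p/k^4$.

### 5.1 Few variables are cheap to flip

Let $\sigma^i$ be $\sigma$ with variable $i$ flipped. Let $a_i$ count the clauses that this flip breaks, and $a_i'$ those that it repairs. The *margin* of $i$ is $h_i=a_i-a_i'$. Let $N(s)$ be the fraction of variables with $h_i\le s$.

**Claim 1.** *W.h.p. $N(2M)\le x_0/4$. If $p<k^{-2}$, then w.h.p. $N(s)=O(pd(s+1))$ for $0\le s\le1/p$.*

*Proof.* Let $z=\max(\sqrt\eta,\frac12)$. For a set $D$ of $xn\le n/k^2$ variables,
$$\begin{aligned}\tfrac1n\ln\mathbf E_\sigma z^{\sum_Dh_i}&\le-\lambda x(1-z)+\eta t\big[(1+x(z^{-1}-1))^k-1\big]+o(1)\\&\le-x\big[\lambda(1-z)(1-\eta/z)-O(1)\big]\le-x\big[\tfrac k2\ln2-O(1)\big].\end{aligned}$$
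The last step uses (3) if $z=\sqrt\eta$. Otherwise it uses $1-2q\ge I$, which holds for $q\le1/e$.

Take $x=z^{-s}d$ with $s\ge0$. A union bound gives $\mathbf P_\sigma(N(s)\ge x)\le e^{-2dn}$. By (7), w.h.p. $N(s)\le z^{-s}d$, provided this bound is at most $k^{-2}$. This settles the case $p\ge k^{-2}$. For $p<k^{-2}$ it gives $N(2/p)=O(d)$, and we must gain a factor $p$.

Let $n_{a,a'}$ be the fraction of $i$ with $(a_i,a_i')=(a,a')$. For fixed $a,a'$, the following hold w.h.p. up to additive errors $o(1)$:
$$(a+1)n_{a+1,a'}\ge\eta\lambda n_{a,a'},\qquad\eta(a'+1)n_{a,a'+1}\le\lambda n_{a,a'},\qquad n_{a',a}\ge e^{\beta(a'-a)}n_{a,a'}.\tag{10}$$

To prove this, note that by (5) and Lemma 2, a new clause multiplies $\mu_F(\sigma)$ by at least $\eta-o(1)$ if $\sigma$ satisfies it. Otherwise it multiplies $\mu_F(\sigma)$ by at most $\eta^{-1}+o(1)$. The clauses counted by $a_i$ have total intensity $\lambda+o(1)$, as do those counted by $a_i'$. The Mecke formula for Poisson processes thus gives the first two inequalities in expectation. The third holds in expectation by the substitution $\sigma\mapsto\sigma^i$, since $w(\sigma^i)=(1+o(1))e^{-\beta h_i}w(\sigma)$ for isolated $\sigma$.

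Adding a clause or flipping a variable changes each $n_{a,a'}$ by $o(1)$. So the inequalities in expectation remain valid after multiplying both sides by a bounded nonnegative Lipschitz function of finitely many $n_{a,a'}$. Choose for this function the positive part of the amount by which the inequality fails. Its second moment is then $o(1)$, which proves (10).

Let $n_s$ be the fraction of variables of margin $s$. Take integers $0\le s,j\le1/p$ and a pair with $a-a'=s$. If $a'\le\lambda$, raise $a$ by $j$ using the first inequality in (10). Otherwise lower $a'$ by $j$ using the second. Since $2/p\le p\lambda$, each step loses a factor $1-O(p)$.

Summing over pairs, and using that the degree distribution is tight, we get $n_s=O(n_{s+j})+o(1)$. Averaging over $j$ gives $n_s=O(pd)$. Finally, the third inequality gives
$$N(0)\le\sum_{s\ge0}e^{-s}n_s+o(1)\le O(pd)+e^{-1/p}=O(pd).\qquad∎$$

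### 5.2 Closed sets are small

A *link* of a set $D$ is a clause with at least two variables in $D$ and no $\sigma$-true literal outside $D$. Its *rank* is the number of its positions occupied by $D$, minus one. Ranks of collections are added.

Let $\ell_i$ count the links of $D$ that contain $i\in D$. Then $\sum_D\ell_i$ is at most twice the total rank. Call $D$ *closed* if $h_i\le\ell_i$ for all but at most $J$ of its elements. Connectivity in $D$ will mean connectivity through links. Components of a closed set are closed.

By (5), $\mu_{F+c}\le K\mu_F$ for every formula $F$ and clause $c$, where $K=e^{2\beta}/\eta=O(q^{-3})$. This permits a union bound even though $\sigma$ depends on $F$. Put $\Lambda=4Kk^2t$.

Let $\mathcal A(F,\sigma)$ be any family of at most $a$ sets of size $s=xn$. Consider pairs $(D,L)$ such that $L\subset F$ is a collection of links of $D$ of rank at least $\kappa$, and $D\in\mathcal A(F\setminus L,\sigma)$. For $1\le z\le1/(2kx)$, the expected number of such pairs is at most
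$$a\,z^{-\kappa}\exp(\Lambda xzs).\tag{11}$$
Indeed, the links with $j$ positions in $D$ have intensity at most $tn\binom kj(2x)^j$. The multivariate Mecke formula, with a factor $K$ per clause of $L$, gives the bound
$$az^{-\kappa}\exp\Big(Ktn\sum_{j\ge2}\binom kj(2x)^jz^{j-1}\Big),$$
and this is at most (11).

**Claim 2.** *W.h.p. no closed set has size $xn$ with $x_0\le x\le x_0+2d$.*

*Proof.* Apply (11) to all sets of size $s=xn$, so that $a\le(e/x)^s$.

If $p\ge k^{-2}$, take $z=1/(\Lambda x)\ge2^{k/20}$. W.h.p. every such set has total rank at most $20s$, so half of its elements have $\ell_i\le80$. If it is closed, then $x/2\le N(2M)+o(1)$, contradicting Claim 1.

If $p<k^{-2}$, take $z=e$. W.h.p. the total rank is at most $(e\Lambda x+2k)s$, so half of the elements have $\ell_i\le4(e\Lambda x+2k)\le1/p$. For a closed set, Claim 1 gives
$$x/2=O(pd\Lambda x)+O(kpd).$$
This is impossible, since $pd\Lambda=O(k^{-5})$ and $x\ge k^2pd$. ∎

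**Claim 3.** *W.h.p. only $o(n)$ variables lie in connected closed sets with size between $\ln\ln n$ and $x_0n$.*

*Proof.* Put $\rho=k^2x_0$ and $\gamma=\Lambda\rho$. Throughout the main range $\gamma=O(1/k)$, and so $\gamma^{M/4}\le2^{-k}\le\rho$. We work on the event $N(2M)\le x_0$.

Let $D$ be connected and closed, of size $s\le x_0n$. Let $s_1$ count its elements with $\ell_i>M$ or $h_i>\ell_i$. Its total rank is at least
$$\kappa=\max\{s-1,\ M(s_1-J)/2\}.$$
Choose a collection $L$ of at most $Ms$ links with rank at least $\kappa$. In $F\setminus L$, the other $s-s_1$ elements have margin at most $h_i+\ell_i\le2M$. At most $x_0n+k|L|\le\rho n$ variables have margin at most $2M$ in $F\setminus L$.

We may therefore use (11) with $a=(\rho n)^{s-s_1}n^{s_1}/((s-s_1)!\,s_1!)$ and $z=n/(\Lambda s)$. The expected number of such $D$ is at most
$$\binom s{s_1}\Big(\frac{e^2n}s\Big)^s\rho^{s-s_1}\Big(\frac{\Lambda s}n\Big)^\kappa\le n\binom s{s_1}e^{2s}\gamma^{\kappa+1}\rho^{-s_1}.$$
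Since $\kappa+1\ge s/2+M(s_1-J)_+/4$, the sum over $s_1$ is at most $n\rho^{-J}(2e^2\sqrt\gamma)^s\le n\rho^{-J}2^{-s}$. Multiply by $s$ and sum over $s\ge\ln\ln n$. ∎

### 5.3 Additivity

Let $\mathcal I$ be the set of sampled variables. Let $\tau$ minimize $U$ over $\mathcal B(\sigma)$, subject to prescribed values on some subset of $\mathcal I$. W.h.p. $\sigma$ is isolated and all degrees are $o(n)$. Then the set $D_\tau$ where $\tau$ differs from $\sigma$ has size at most $dn$.

For $i\in D_\tau\setminus\mathcal I$, we have $U(\tau)-U(\tau^i)\le0$. A clause contributes equally to this difference and to $h_i$ unless it is a link of $D_\tau$ containing $i$. In that case the two contributions differ by at most one. Hence $h_i\le\ell_i$.

Links persist when a set is enlarged, so any union of $\mathcal I$ with sets $D_\tau$ is closed. Let $D$ be the union of all of them. Adding the sets one at a time and using Claim 2 gives $|D|<x_0n$. All free variables lie in $D$, which proves the first assertion.

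All assignments that agree with $\sigma$ outside $D$ lie in $\mathcal B(\sigma)$. On these assignments, $U$ is a sum of functions of the individual components of $D$. By Claim 3, w.h.p. the components meeting $\mathcal I$ have fewer than $\ln\ln n$ elements. W.h.p. the variables of $\mathcal I$ are farther apart than this in $F$, so they lie in different components. Minimizing over each component separately proves additivity. ∎

## 6 Proof of Proposition 6

Remove the last variable $v$ and its clauses from $F_{n+1}$, and call the result $F^-$. Up to couplings that change expected logarithms by $o(1)$:

- $F_n$ is $F^-$ with $\mathrm{Po}((k-1)r)$ further clauses;
- the clauses containing $v$ and $\bar v$ leave independent families $B_+$ and $B_-$, each of $\mathrm{Po}(kr/2)$ uniform $(k-1)$-clauses.

The density of the law of $F^-$ with respect to that of $F_n$ tends to $1$ in $L^2$. So Lemmas 2 and 4 apply to $F^-$. We use the telescoping bound
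$$\psi(y)\ge\liminf_n\Big(\mathbf E\ln\frac{\mathcal Z(F_{n+1})}{\mathcal Z(F^-)}-\mathbf E\ln\frac{\mathcal Z(F_n)}{\mathcal Z(F^-)}\Big).\tag{12}$$
By Lemma 2, outside a superpolynomially unlikely event, both logarithms are bounded linearly in the number of added clauses. We may thus truncate that number.

**Adding a variable.** For a cluster of $F^-$, let $\Delta_\pm$ count the clauses of $B_\pm$ all of whose literals are frozen false. Costs are nonnegative integers, and by Lemma 4 they add. So the following holds for all but $o(1)$ of the weight.

- The minimum energy of the cluster rises by $\min(\Delta_+,\Delta_-)$.
- The literal $v$ is frozen false exactly when $\Delta_+<\Delta_-$.
- Any fixed number of other random variables keep their *state*: frozen true, frozen false or free.

Likewise, passing to $F_n$ raises the minimum by the number of added clauses whose literals are all frozen false.

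**Pinning.** Choose $\theta$ uniformly from $\{0,\dots,\Theta-1\}$, and reveal the states $\alpha$ of $\theta$ random variables. Let $\mu_\alpha$ be the probability of $\alpha$. Let $f_\alpha(\ell)$ be the conditional probability that the literal $\ell$ is frozen false.

Given $\alpha$, the states of $J$ further random variables are nearly independent on average. Indeed, let $H_\theta\in[0,\ln3]$ be the mean conditional entropy of one random state. The mean relative entropy between the joint law and the product law is $\sum_{j<J}(H_\theta-H_{\theta+j})$. Its average over $\theta$ is at most $J^2\ln3/\Theta$, and Pinsker's inequality applies. Below, $o'(1)$ tends to zero when $n\to\infty$ and then $\Theta\to\infty$.

Regard $f_\alpha$ as a random variable by evaluating it at a uniform literal. Its law is admissible except for a set of $\alpha$ of weight $o(1)$. The first-moment condition follows from Lemma 4. The second moment is the mean fraction of literals frozen false in two conditional samples. By Lemma 2(ii), this is at most $\frac12(\frac12+\frac1k+2d)+o(1)$.

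Since the pinned states survive the addition of $v$, the first ratio in (12) is $\sum_\alpha\mu_\alpha X_{f_\alpha}$. The new weights and marginals are
$$\mu_\alpha^+=\frac{\mu_\alpha X_{f_\alpha}}{\sum_{\alpha'}\mu_{\alpha'}X_{f_{\alpha'}}},\qquad f_\alpha^+(v)=S_{f_\alpha}.\tag{13}$$
These identities hold up to errors $o'(1)$ in probability, with errors in the marginals weighted by $\mu_\alpha^+$.

**Identifying the marginals.** Define functions $g_L$ of a literal recursively, starting from $g_0=\frac12$. To compute $g_{L+1}(\ell)$, delete the clauses containing $\ell$ or $\bar\ell$, and evaluate $S$ on these two families with the values of $g_L$ in the remaining formula as inputs. The formula is locally a Poisson tree, so the empirical law of $g_L$ converges to $\mathcal S^L\delta_{1/2}$. It is admissible w.h.p., by Lemma 5(i) and because $g_L(\ell)+g_L(\bar\ell)\le1$.

For a uniform literal $\ell$ of $F_n$, let
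$$\mathcal D_{n,L}=\mathbf E\sum_\alpha\mu_\alpha\big(f_\alpha(\ell)-g_L(\ell)\big)^2.$$
By symmetry, we may take $\ell=v$ in $F_{n+1}$. Then (13), Jensen's inequality for $1/x$, and Lemma 5(ii) give
$$\mathcal D_{n+1,L+1}\le\mathbf E\sum_{\alpha,\alpha'}\mu_\alpha\mu_{\alpha'}\frac{X_{f_\alpha}}{X_{f_{\alpha'}}}(S_{f_\alpha}-S_{g_L})^2+o'(1)\le\tfrac12\mathcal D_{n,L}+o'(1).$$
Inadmissible terms are negligible because $X\ge\eta^{|B_+|}$ and Poisson variables have all exponential moments. Hence $\mathcal D_{n,L}\le2^{-L}+o'(1)$.

For a bounded number of added clauses, both logarithms in (12) are Lipschitz in the inputs, with distances averaged over $\mu_\alpha$. So we may replace every $f_\alpha$ by $g_L$ and let $n$, $\Theta$ and $L$ tend to infinity, in that order. The two terms of (12) converge to the two terms of $\Phi_r(y,\pi_{r,y})$. ∎

## 7 Small $p$ and proof of Proposition 7

Add $\mathrm{Po}(\sqrt n)$ random $(k-1)$-clauses to $F_n$ and to $F^-$. This changes neither $\psi$ nor the validity of (12), and Lemma 2 still applies. Adding finitely many random clauses of length $k-1$ or $k$ now changes the law of $F^-$ by $o(1)$ in total variation.

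Write $\langle\cdot\rangle$ for the weighted average over clusters. Write $[\cdot]$ for the average within a cluster with weights $e^{-\beta U}$. Let $N_\pm(\tau)$ count the clauses of $B_\pm$ violated by $\tau$, and put
$$Y_\pm=[e^{-\beta N_\pm}]^{y/\beta},\qquad\varrho=\frac{\langle\min(Y_+,Y_-)\rangle}{\langle Y_++Y_-\rangle}\le\frac12.$$
Up to $o(1)$, the first term of (12) is at least
$$\mathbf E\ln\langle\max(Y_+,Y_-)\rangle\ge\ln2+\mathbf E\ln\langle Y_+\rangle-\mathbf E(\varrho+\varrho^2).\tag{14}$$

**The main terms.** Up to $o(1)$, a random $j$-clause with violation indicator $V$ multiplies $\mathcal Z$ by $1-g_j$, where
$$g_j=\big\langle1-(1-(1-e^{-\beta})[V])^{y/\beta}\big\rangle=\sum_{l\ge1}c_l\langle[V]^l\rangle,\qquad c_l\ge0,\quad\sum_lc_l=b.$$
Add the clauses one at a time. Up to $o(1)$, this shows that $\mathbf E\ln\langle Y_+\rangle$ minus the clause term of (12) equals
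$$\tfrac{kr}2\mathbf E\ln(1-g_{k-1})-(k-1)r\,\mathbf E\ln(1-g_k)\ge-r\,\mathbf E\big(\tfrac k2g_{k-1}-(k-1)g_k\big)-kr\,\mathbf Eg_{k-1}^2.$$
Averaging $[V]^l$ over the clause gives $[Q_l^j]$, where $Q_l$ is the fraction of literals false in $l$ samples from the cluster. By (4) with $a=\frac12$, the first term on the right is at least $-tb$. Since $g_j\le b\langle[V]\rangle$, Lemma 2(ii) bounds the second by $O(k2^{-k})$.

**The denominator of $\varrho$.** By concavity, $\langle Y_\pm\rangle\ge\langle[\eta^{N_\pm}]\rangle$, and the latter has mean $e^{-b\lambda}$. For assignments at distance $xn$ and $z\in[0,1]$,
$$\mathbf Ez^{N_+(\sigma)+N_+(\tau)}=\exp\big(-2\lambda(1-z)+\lambda(1-z)^2(1-x)^{k-1}\big).\tag{15}$$
By Lemma 2(ii), the relative variance of $\langle[\eta^{N_\pm}]\rangle$ is therefore $O(k2^{-k})$. So $\langle Y_++Y_-\rangle\ge2(1-1/k)e^{-b\lambda}$, except with probability $O(k^32^{-k})$.

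**The numerator of $\varrho$.** For $\sigma$ in the cluster, write $Y_\pm=\eta^{N_\pm(\sigma)}G_\pm^{y/\beta}$, where $G_\pm=[e^{-\beta(N_\pm-N_\pm(\sigma))}]$. The cluster has diameter at most $2dn$, so Jensen's inequality gives
$$\mathbf E\,\eta^{N_\pm(\sigma)}G_\pm^{2k}\le\exp\big(-b\lambda+2kd\lambda(e^{2k\beta}+e^{-2k\beta}-2)\big)\le2e^{-b\lambda}.$$
The cases $G_\pm>2$ thus contribute $O(4^{-k}e^{-b\lambda})$ to the mean of the numerator.

The rest is at most $2^{y/\beta}\Xi$, where $\Xi=\langle[\eta^{\max(N_+,N_-)}]\rangle$. By (17) below, $\mathbf E\Xi=2e^{-b\lambda}\epsilon(\lambda,\eta)$. Since a maximum is at least the average, (15) with $z=\sqrt\eta$ gives $\mathbf E\Xi^2=O(2^{-k}e^{-2b\lambda})$. Altogether,
$$\mathbf E(\varrho+\varrho^2)\le(1+O(1/k))\,\epsilon(\lambda,\eta)+O(k^32^{-k}).$$
By (16) and (17), $\epsilon(\lambda,\eta)=O(k^{-1/2}2^{-k/2})$. Substituting into (14) and (12) completes the proof. ∎

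## References

1. D. Achlioptas, A. Naor, Y. Peres. On the maximum satisfiability of random formulas. *J. ACM* 54 (2007). Numbering follows arXiv:math/0305151.
2. M. Bayati, D. Gamarnik, P. Tetali. Combinatorial approach to the interpolation method and scaling limits in sparse random graphs. *Ann. Probab.* 41 (2013).
3. M. Mézard, G. Parisi. The cavity method at zero temperature. *J. Stat. Phys.* 111 (2003). Also M. Mézard, R. Zecchina, *Phys. Rev. E* 66 (2002).
4. A. Coja-Oghlan, K. Panagiotou. The asymptotic $k$-SAT threshold. *Adv. Math.* 288 (2016).
5. J. Ding, A. Sly, N. Sun. Proof of the satisfiability conjecture for large $k$. *Ann. of Math.* 196 (2022).
6. D. Panchenko. On the $K$-sat model with large number of clauses. arXiv:1608.06256.
7. D. Panchenko. The Mézard–Parisi formula, arXiv:2610.39545; The satisfiability threshold for random $K$-SAT and the zero-temperature Mézard–Parisi formula, arXiv:2611.35973.
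8. OpenAI. The Mézard–Parisi formula for diluted spin glasses. Preprint, 2026.
9. Z. Bartha, N. Sun, Y. Zhang. Breaking of 1RSB in random MAX-NAE-SAT. arXiv:1904.08891.
10. S. Franz, M. Leone, *J. Stat. Phys.* 111 (2003); D. Panchenko, M. Talagrand, *Probab. Theory Related Fields* 130 (2004).
11. R. Monasson. Structural glass transition and the entropy of the metastable states. *Phys. Rev. Lett.* 75 (1995).
12. D. Achlioptas, A. Coja-Oghlan. Algorithmic barriers from phase transitions. FOCS 2008.
13. M. Aizenman, R. Sims, S. Starr. Extended variational principle for the Sherrington–Kirkpatrick spin-glass model. *Phys. Rev. B* 68 (2003).
14. A. Montanari. Estimating random variables from random sparse observations. *Eur. Trans. Telecommun.* 19 (2008). Also A. Coja-Oghlan, F. Krzakala, W. Perkins, L. Zdeborová, *Adv. Math.* 333 (2018).

## Appendix A: Basic estimates

Regard $I$ as a function of $q$. Taylor expansion gives $p^2/2\le I\le p^2$. With $s=\sqrt q$, we have $I(s^2)-(1-s)^2=2sI(s)\ge0$. The function $2(1-s)^2-I(s^2)$ vanishes at $s=1$ and has derivative $-4I(s)$. Hence $\frac12<\varphi\le1$. Also $\varphi\le2/(1+\sqrt q)^2$.

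For $y\in W$, the quantities $\eta$, $b$ and $1-\sqrt\eta$ are within factors $1+O(k^{-2})$ of their values at $y_0$. This proves (3).

From here on, $z=\sqrt\eta e^{i\theta}$, and $\int$ denotes the average over $\theta\in[-\pi,\pi]$. Since $|1-z|^2=(1-\sqrt\eta)^2+2\sqrt\eta(1-\cos\theta)$,
$$\int e^{-\lambda(1-1/k)|1-z|^2}=O(p\zeta),\quad\text{and it is }O(p\zeta/\sqrt k)\text{ if }p\le\tfrac12.\tag{16}$$

Let $N,N'$ be independent $\mathrm{Po}(\lambda)$ variables. Exponential tilting and the identity $\sum_j\eta^{|j|/2}e^{ij\theta}=b/|1-z|^2$ give
$$\epsilon(\lambda,\eta)=\tfrac12e^{b\lambda}\,\mathbf E\eta^{\max(N,N')}=\frac12\int\frac{b}{|1-z|^2}e^{-\lambda|1-z|^2}.\tag{17}$$
We have $|1-z|\ge b/2$ and $\big|\partial_y|1-z|^2\big|\le|1-z|$. Differentiating (17) therefore yields
$$\lambda\,\partial_\lambda\epsilon=O(k\zeta),\qquad\partial_y\epsilon=O(k\zeta/p).\tag{18}$$
These bounds persist when $\lambda$ changes by a factor $1+O(1/k)$.

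## Appendix B: Proof of Lemma 5

Let $\nu$ be the intensity measure of $B_+$, and put $\delta^2=\mathbf E(f-g)^2$. Admissibility and telescoping of the products give
$$\lambda(1-p/k^2)\le\nu(u)\le\lambda,\qquad\nu(u^2)=O(\lambda2^{-k}),$$
$$\nu(|u_f-u_g|)\le2k\lambda\delta,\qquad\nu((u_f-u_g)^2)=O(k^2\lambda2^{-k}\delta^2).\tag{19}$$

**Pointwise bounds.** Define
$$P_\pm=\prod_{B_\pm}(1-bu_c),\quad Y=\ln\frac{P_+}{P_-},\quad Q=\frac1{1+e^{-Y}},\quad V=\sum_{B_+\cup B_-}u_c(1-u_c),\quad\Gamma=\int e^{-V|1-z|^2/2}.$$
Let $\Pi=\mathbb Ez^{\Delta_+}\bar z^{\Delta_-}$. The identity $|1-u+uz|^2=1-bu-u(1-u)|1-z|^2$ shows that
$$|\Pi|\le\sqrt{P_+P_-}\,e^{-V|1-z|^2/2}.$$
The derivative $\partial\Pi/\partial u_c$ obeys the same bound with an extra factor $O(|1-z|/q)$. Fourier inversion gives $\mathbb E[\eta^{\Delta_+};\Delta_+=\Delta_-]=\int\Pi\le X\Gamma$, and
$$\mathbb E[\eta^{\Delta_+};\Delta_+\ge\Delta_-]=\int\frac\Pi{1-\bar z},\qquad\mathbb E\eta^{\max(\Delta_+,\Delta_-)}=\int\frac{b\,\Pi}{|1-z|^2}.$$

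Let $e_1,e_2$ be these last two quantities divided by $P_++P_-$. Then $e_2\le\frac12$ and
$$X=(P_++P_-)(1-e_2),\qquad S-Q=\frac{Qe_2-e_1}{1-e_2}.$$
Both kernels have modulus at most $2/|1-z|\le4/b$, and $|\partial\ln P_\pm/\partial u_c|\le b/\eta$. Hence
$$e_1,\ e_2,\ |S-Q|=O(\Gamma/p),\qquad\frac{\partial(S-Q)}{\partial u_c}=O(\Gamma/q).\tag{20}$$

The lower-tail bound for nonnegative Poisson sums gives
$$\mathbf P\big(V<2\lambda(1-1/k)\big)\le\exp(-\lambda2^{k/2})\le(p\zeta)^2.\tag{21}$$
Together with (16), this gives $\mathbf E\Gamma^2=O(p^2\zeta^2)$. So far we have used no lower bound on $p$.

**Part (i).** By symmetry, $1-2\mathbf ES=\mathbf E(X^{-1}\int\Pi)$, which lies in $[0,\mathbf E\Gamma]$. The bound on $\mathbf E(S-\frac12)^2$ follows from (20) and $\mathbf EY^2\le2(b/\eta)^2\nu(u^2)$. Next,
$$\mathbf E\ln X=\ln2+\nu(\ln(1-bu))+\mathbf E\ln\cosh(Y/2)+\mathbf E\ln(1-e_2).\tag{22}$$
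Dropping the third term and using (4),
$$\Phi_r(y,\pi)\ge\ln2-rb\big(\tfrac k2m_1^{k-1}-(k-1)m_1^k\big)-O(k2^{-k}/q+\zeta)\ge A(y)-d/2 .$$

**Part (ii).** We have $X_f/X_{f'}\le P_+^f/P_+^{f'}+P_-^f/P_-^{f'}$. Weighting by one of these two terms multiplies the intensity of one family by
$$\omega=\frac{1-bu_f}{1-bu_{f'}}\in[1-u_f,\ 1/\eta].$$
The normalizing factor is $e^{\nu(\omega-1)}$. It is bounded, because
$$\nu(\omega-1)\le b\,\nu(u_{f'}-u_f)+b^2\nu(u_{f'}^2)/\eta=O(1/k).$$
It therefore suffices to bound $\|S_f-S_g\|_2$ under the tilted law, for which (21) still holds.

Under this law, (19) and Cauchy–Schwarz show that $Y_f-Y_g$ has mean $O(q^{-2}k^22^{-k}\delta)$ and variance $O(q^{-3}k^32^{-k}\delta^2)$. Hence $\|Q_f-Q_g\|_2=O(\delta/k)$.

For the remainder, let $\Sigma=\sum_c|u_{f,c}-u_{g,c}|$, so that $\|\Sigma\|_2=O(k\lambda\delta/q)$. Let $\mathcal A$ be the event that $\min(V_f,V_g)<2\lambda(1-1/k)$. Integrate (20) along the segment from $u_f$ to $u_g$, on which $V$ is concave. This gives
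$$|(S-Q)_f-(S-Q)_g|=O\big((p\zeta+\mathbf 1_{\mathcal A})\Sigma/q\big).$$
The event $\mathcal A$ is decreasing in the Poisson families and $\Sigma$ is increasing. By Harris's inequality, $\mathbf E\mathbf 1_{\mathcal A}\Sigma^2\le\mathbf P(\mathcal A)\,\mathbf E\Sigma^2$. The $L^2$ norm of the remainder is thus
$$O\big(k^2\zeta\delta/(pq^2)\big)=O(\delta/k).$$
This proves (ii) for large $k$. ∎

## Appendix C: Proof of Theorem 2

Assume $q\ge q_0$, and let constants depend on $q_0$. Take $\pi=\pi_{r,y}$ in the main range and $\pi=\delta_{1/2}$ in the small range. We first show that
$$\Phi_r(y,\pi)=A(y)-tb^22^{-k-1}-\epsilon(\lambda,\eta)+O(k^22^{-k/2}\zeta).\tag{23}$$

By Lemma 5(i), or trivially for $\delta_{1/2}$, we have $1-2m_1=O(p\zeta)$ and $m_j=2^{-j}(1+O(2^{-k/2}))$ for $j\le3$. Expand (22) and the clause term in powers of $b$. Use $\ln\cosh(Y/2)=Y^2/8+O(Y^4)$, together with
$$\mathbf EY^2=krb^2m_2^{k-1}+O(k4^{-k}),\qquad\mathbf EY^4=O(k^24^{-k}).$$
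The terms of first and second order are
$$-rb\big(\tfrac k2m_1^{k-1}-(k-1)m_1^k\big)=-tb+O(k^2\zeta^2),$$
$$rb^2\big(-\tfrac k8m_2^{k-1}+\tfrac{k-1}2m_2^k\big)=-tb^22^{-k-1}+O(k^22^{-3k/2}).$$
The higher-order terms total $O(k^24^{-k})$.

It remains to evaluate $\mathbf E\ln(1-e_2)=-\mathbf Ee_2+O(\zeta^2)$. Unconditionally, $\Delta_\pm$ are independent Poisson variables with mean $\nu(u)=\lambda(1+O(k\zeta))$. So (17) gives
$$\frac{\mathbf E[e_2(P_++P_-)]}{\mathbf E(P_++P_-)}=\epsilon(\nu(u),\eta).$$
The relative variance of $P_\pm$ is $e^{b^2\nu(u^2)}-1=O(k2^{-k})$, and $\|e_2\|_2=O(\zeta)$. Cauchy–Schwarz and (18) now give (23).

Set $r=r_k(p)$, so that $\mathsf e(r)=qt$. By (8), $A(y)+qty$ exceeds its value at $y_0$ by $\Omega((y-y_0)^2/p^2)$. The two correction terms in (23) have $y$-derivatives $O(k\zeta/p)$. So optimizing over $y$ changes the value at $y_0$ by only $O(k^2\zeta^2)$. Using (18) and (1) to replace $\lambda$ by $(k\ln2)/I$, we get
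$$\inf_{y\in W}\big(\Phi_r(y,\pi)+qty\big)=\ln2-tI-\frac{p^2\ln2}{2^{k+1}I}-\epsilon_k(p)+O(k^22^{-k/2}\zeta).\tag{24}$$

In the main range, the left side is zero by Theorem 1. This proves (a). In the small range, it is nonnegative by Lemma 1. It is also $O(k^{-3/2}2^{-k/2})$, by Proposition 7, Lemma 3 and (23).

For $p\le\frac12$, the integral (17) is concentrated on $\theta$ of order $p/\sqrt k$. Laplace's method gives, uniformly in $p$,
$$\epsilon_k(p)\sim c(p)\frac{2^{-k\varphi}}{\sqrt k},\qquad c(p)=\frac{p\sqrt I}{4(1-\sqrt q)^2q^{1/4}\sqrt{\pi\ln2}}.$$
Here $c(p)\asymp1$ and $\varphi<0.7$, and in the small range $\zeta\asymp2^{-k/2}$. So (24) proves (b).

Finally, $\varphi$ is continuous and exceeds $\frac12$ on $(0,1]$. As $p\to0$, we have $\varphi\to\frac12$ and $c(p)\to(2\pi\ln2)^{-1/2}$. Part (b) therefore gives (c) for the supremum over $p\le\frac12$. For $p\ge\frac12$, the bound $O(k2^{-k\varphi})$ of [1] is exponentially smaller. ∎
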